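# The lower-tail lens for last passage percolation and directed polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We condition last passage percolation, or a directed polymer, with general i.i.d. weights on a lower-tail large deviation, and find the macroscopic law of the path. In the plane, the path converges to a uniformly chosen member of a deterministic family of disjoint curves, and these curves foliate a convex lens. At positive temperature the quenched polymer measure has the same deterministic limit. This answers a question of Lin and Tsai. In every dimension, the rate function is convex and continuously differentiable, and the mean current of the path converges to the unique, absolutely continuous solution of a congested transport problem. We use no integrability, log-concavity, or moment assumption.

## 1. Introduction

This paper concerns directed paths in a random environment on $\mathbb Z^d$, $d\ge2$, at temperature $T\ge0$. Let $(\omega_x)$ be i.i.d. positive weights. A directed path $\xi=(x_0,\dots,x_n)$ has steps in $\{e_1,\dots,e_d\}$ and weight $\omega(\xi)=\sum_{k=1}^n\omega_{x_k}$. Writing $|\cdot|$ for the $\ell^1$ norm, set
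$$
L(x,y)=T\log\sum_{\xi:x\to y}d^{-|y-x|}e^{\omega(\xi)/T}\quad(T>0),\qquad L(x,y)=\max_{\xi:x\to y}\omega(\xi)\quad(T=0).\tag{1.1}
$$
Let $\mathbf 1=(1,\dots,1)$ and $L_N=L(0,N\mathbf 1)$. For $T>0$, the polymer measure $\mathbf P^\omega$ samples a path $\Gamma$ from $0$ to $N\mathbf 1$ with probability proportional to $e^{\omega(\Gamma)/T}$. The case $T=0$ is Last Passage Percolation (LPP), where $\Gamma$ is the maximizing path, or geodesic. By superadditivity, $\ell_*=\lim\mathbb EL_N/N\in(0,\infty]$ exists.

We assume that the distribution function $F$ of the weights has a continuous positive density $f$ on $(0,\infty)$, and that
$$
\beta(w):=\frac{wf(w)}{F(w)}\quad\text{satisfies}\quad\lim_{w\downarrow0}\beta(w)=\alpha\in(0,\infty),\qquad\lim_{w\to\infty}\beta(w)=0.\tag{1.2}
$$
Examples are the gamma, Weibull and half-normal laws, and $F(w)=1-(1+w)^{-k}$ for any $k>0$.

The two tails of $L_N$ have different mechanisms [Kes86, Joh00]. One good path is enough to make $L_N$ large, and in solvable models the conditioned path stays near a straight line [DZ99, GHZ23]. To make $L_N$ small, all paths must be suppressed, at a cost of order $N^d$. Deuschel and Zeitouni [DZ99] asked what the path then looks like. Basu, Ganguly and Sly [BGS19] proved that the geodesic does not concentrate around any deterministic curve, for monotone or log-concave densities. Their argument does not identify a limit.

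Lin and Tsai [LT21] met the same phenomenon in the short-time deep lower tail of the KPZ equation. In their optimal environment, the minimizing paths form a one-parameter family that fills a lens. They asked whether the law of the conditioned LPP geodesic also spans a lens [LT21, Remark 4.4]. Our main result shows that it does, for every law satisfying (1.2) and at every temperature.

For $d=2$ we use the coordinates $t=y_1+y_2$ and $r=y_1-y_2$ on $[0,1]^2$. The rescaled path $\Gamma/N$ is then the graph of a $1$-Lipschitz function $\Gamma_N:[0,2]\to\mathbb R$.

**Theorem 1.1.** *Let $d=2$, $T\ge0$ and $\ell\in(0,\ell_*)$. There is a deterministic continuous function $\gamma:[0,2]\times[0,1]\to\mathbb R$ with the following properties, where $\mathsf U$ is uniform on $[0,1]$.*

*(a) Conditionally on $L_N\le\ell N$, the path $\Gamma_N$ converges in law in $C[0,2]$ to $\gamma(\cdot,\mathsf U)$.*

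*(b) If $T>0$, the random measure $\mathbf P^\omega(\Gamma_N\in\cdot)$ converges in conditional probability to the law of $\gamma(\cdot,\mathsf U)$.*

*(c) The curves $\gamma(\cdot,u)$, $u\in[0,1]$, meet only at their endpoints. Their union is the lens*
$$\Omega=\{(t,r):|r|\le\gamma(t,1)\},$$
*and $\gamma(\cdot,1)$ is concave and positive on $(0,2)$. For every $t\in(0,2)$, the variable $\gamma(t,\mathsf U)$ has a density. This density is locally bounded in the interior of $\Omega$, and its support is the whole cross-section of $\Omega$.*

**Remark 1.2.** The function $\gamma$ is the unique solution of a concave maximization problem; see Lemma 4.1. The theorem also holds conditionally on $L_N=s_N$, for any sequence with $s_N/N\to\ell$.

**Remark 1.3.** The unconditioned planar polymer is localized [CSY03]. By (b), a single conditioned environment spreads the polymer over a region of macroscopic width.

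**Remark 1.4.** We do not treat the continuum KPZ equation, and we do not obtain a closed formula for $\gamma$. For $d\ge3$ we identify the limiting current (Theorem 1.5), but not the law of the whole path.

### 1.1. Discussion of the heuristic

Suppose that $L(0,Ny)\approx Nh(y)$. Holding the free energy to a slope $p$ should have a cost $\sigma(p)$ per site. The conditioned profile should then minimize $\int\sigma(\nabla h)$ subject to $h(\mathbf 1)-h(0)\le\ell$. The Euler–Lagrange equation says that $j=-\nabla\sigma(\nabla h)$ is a divergence-free flow from $0$ to $\mathbf 1$. The environment only pays to suppress paths that compete for the maximum, so one expects $\Gamma$ to follow a random streamline of $j$.

#### 1.1.1. Challenges in making the heuristic rigorous

First, large deviations at speed $N^d$ do not see the path, since changing $O(N)$ weights can move it. Second, no formula for $\sigma$ is available, and its smoothness and strict convexity cannot be assumed. The dual problem has linear growth, so a flow could a priori concentrate on a curve. Third, a mean current does not determine a law on paths, because paths could switch between streamlines.

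### 1.2. Our method

Condition on the lower tail and on all weights other than $\omega_x$. Then $\omega_x$ has its original law, cut off at a barrier $b_x$. We show that the probability of visiting $x$ is proportional to the mean of $f(b_x)/F(b_x)$. This exact identity turns a statistic of one path into an average over $N^d$ sites.

Two changes of variables compare that average with the subgradients of a convex rate functional. Shifting the weights up bounds the current from above by every subgradient. Scaling the weights down bounds its total mass from below. The bounds match, which proves convergence and uniqueness together. They match only because the path spends a negligible fraction of its time on very small weights, and we prove this with a maximal inequality.

In the plane, uniqueness substitutes for ellipticity. Cutting the solution with a plane cannot produce a second solution, and this gives the convex lens. A winding argument shows that the streamlines do not touch. Finally, backward paths do not cross, and this rules out switching.

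#### 1.2.1. The result in every dimension

For $p\in\mathbb R^d$, let $A_n(p,\delta)$ be the event that $\omega_x+L(x,y)\le p\cdot(y-x)+\delta n$ for all $x\le y$ in $\{1,\dots,n\}^d$. Inequalities between vectors are coordinatewise. Define
$$
\sigma(p)=\lim_{\delta\downarrow0}\limsup_{n\to\infty}\big(-n^{-d}\log\mathbb P[A_n(p,\delta)]\big),\qquad\Psi(j)=\inf_p\{\sigma(p)+p\cdot j\}.\tag{1.3}
$$
A **flow of strength** $\lambda$ is a finite vector measure $\mu\ge0$ on $[0,1]^d$ such that
$$\langle\nabla h,\mu\rangle=\lambda\,(h(\mathbf 1)-h(0))\quad\text{for all }h\in C^1.$$
We write $\lambda=\operatorname{str}(\mu)$. The **current** of $\Gamma=(x_0,\dots,x_{dN})$ is $J_N=N^{-1}\sum_k(x_k-x_{k-1})\delta_{x_k/N}$.

**Theorem 1.5.** *Let $d\ge2$, $T\ge0$ and $\ell\in(0,\ell_*)$.*

*(a) The limit $\Phi(\ell)=-\lim N^{-d}\log\mathbb P[L_N\le\ell N]$ exists. It is convex and $C^1$ on $(0,\ell_*)$, and $\lambda:=-\Phi'(\ell)>0$. Conditionally on $L_N\le\ell N$, the variable $N^{d-1}(\ell N-L_N)$ converges in law to an exponential variable of rate $\lambda$.*

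*(b) Over flows with an integrable density $j$,*
$$
\Phi(\ell)=\max_j\Big\{\int_{[0,1]^d}\Psi(j)\,dy-\ell\operatorname{str}(j)\Big\}.
$$
*The maximizer $j$ is unique and has strength $\lambda$.*

*(c) The conditional mean of $J_N$ converges weakly to $\lambda^{-1}j\,dy$. If $T>0$, then $\mathbf E^\omega J_N$ converges to this measure in conditional probability.*

### 1.3. Related literature

For first passage percolation, volume-order rate functions were constructed in [CZ03, BGS21], and Verges [Ver24] wrote them as integrals of a local cost. Section 2 follows that line of argument, and we do not regard the existence of $\Phi$ as the new part of Theorem 1.5. The barriers $b_x$ come from [BGS19], where they give tightness of $N(\ell N-L_N)$ in planar LPP. Reading path statistics from derivatives of a limit is a standard idea; see [Bat20].

The closest published analogue of Theorem 1.1 that we know is due to Maślanka and Śniady [MS22]. They proved that sliding paths in uniform square Young tableaux converge to a random meridian. The problem in Theorem 1.5(b) is of congested transport type [CJS08]. Cutting by planes goes back to the theory of saddle surfaces [Rad33].

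### Outline of the rest of the paper

Section 2 constructs $\sigma$ and the optimal flows. Section 3 proves Theorem 1.5. Section 4 analyzes the planar variational problem and proves Theorem 1.1.

## 2. The local cost and optimal flows

### 2.1. The function $\sigma$

For $T>0$, set
$$
\mathsf M(z)=T\log\Big(\frac1d\sum_ie^{z_i/T}\Big),\qquad g(v)=-T\sum_iv_i\log\frac{dv_i}{|v|}\quad(v\ge0).
$$
For $T=0$, set $\mathsf M(z)=\max_iz_i$ and $g=0$. Let $\mathsf m(p)=-\mathsf M(-p)$ and $\mathcal P=\{\mathsf m>0\}$, an open convex set. The Gibbs variational formula gives
$$
\mathsf m(p)=\min_{v\ge0,\,|v|=1}\{p\cdot v-g(v)\},\qquad g(v)=\inf_{p\in\mathcal P}p\cdot v\in[-|v|T\log d,\,0].\tag{2.1}
$$
Let $L^0$ denote (1.1) with all weights zero. By Stirling's formula,
$$
g(y-x)-C\log(2+|y-x|)\le L^0(x,y)\le g(y-x).\tag{2.2}
$$
In particular, $L(x,y)\le p\cdot(y-x)$ when all weights are at most $\mathsf m(p)$.

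We will glue cubes as follows. Cut a box into $k^d$ cubes of side $n$, and let $h$ be a function on the box with increments $O(1)$ along edges. Suppose that $\omega_x+L(x,y)\le h(y)-h(x)+\delta n$ whenever $x\le y$ lie in the same cube. A directed path meets at most $dk$ cubes. Summing over its entry and exit points gives
$$
\omega_x+L(x,y)\le h(y)-h(x)+dk(\delta n+C\log n)\quad\text{for all }x\le y\text{ in the box}.\tag{2.3}
$$

**Lemma 2.1.** *(a) Replacing $\limsup$ by $\liminf$ in (1.3) does not change $\sigma$.*

*(b) The function $\sigma$ is nonincreasing and convex. On $\mathcal P$ we have $0\le\sigma\le-\log F(\mathsf m)$. Off $\mathcal P$ we have $\sigma=\infty$, and $\sigma(p)\to\infty$ uniformly as $\mathsf m(p)\downarrow0$.*

*(c) Let $h$ be $C^1$, or continuous and piecewise affine, on $[0,1]^d$, with $\nabla h$ in a compact convex set $\mathcal C\subset\mathcal P$. For every $\delta>0$, the probability that*
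$$\omega_x+L(x,y)\le N\big(h(y/N)-h(x/N)\big)+\delta N\quad\text{for all }0\le x\le y\le N\mathbf 1$$
*is at least $\exp(-N^d(\int\sigma(\nabla h)+o(1)))$.*

*Proof.* (a) Write $\overline\sigma_\delta$ and $\underline\sigma_\delta$ for the upper and lower limits in $n$. Use (2.3) with $h(x)=p\cdot x$, with $n$ large and fixed, and let $k\to\infty$. Independence gives $\overline\sigma_{2d\delta}(p)\le-n^{-d}\log\mathbb P[A_n(p,\delta)]$. Hence $\overline\sigma_{2d\delta}\le\underline\sigma_\delta$.

(b), except convexity. Monotonicity is clear, and the upper bound follows by making all weights at most $\mathsf m(p)$.

For the lower bound, let $v$ attain the minimum in (2.1). Take an integer vector $z\ge0$ with $|z|=\lfloor n/4\rfloor$ and $z=|z|v+O(1)$. By Jensen's inequality, $L(x,x+z)-L^0(x,x+z)$ is at least the mean weight of a uniform path from $x$ to $x+z$. Sum this over $x$. Each site in a central cube of side $n/2-O(1)$ receives the coefficient $|z|$. So on $A_n(p,\delta)$, the weights in that cube sum to at most $n^d(\mathsf m(p)_++4\delta+o(1))$. Half of them are then at most $w=C(\mathsf m(p)_++\delta)$. For small $w$, this has probability at most $(4F(w))^{cn^d}$. Both remaining claims follow.

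(c), and convexity. Cut the box into $k^d$ cubes. On a cube where $h$ is $C^1$, impose the translate of $A_n(p,\delta/2d)$, with $p$ the gradient at the center. On each of the $O(k^{d-1})$ other cubes, make all weights at most $\min_{\mathcal C}\mathsf m$. For large $k$, (2.3) gives the required event.

Letting $k\to\infty$ proves (c) for piecewise affine $h$. Now let $p=\vartheta p'+(1-\vartheta)p''$ with $p',p''\in\mathcal P$. The function $p\cdot y$ is a uniform limit of piecewise affine functions whose gradients alternate between $p'$ and $p''$, in proportions $\vartheta$ and $1-\vartheta$, on slabs normal to $p'-p''$. Hence $\sigma(p)\le\vartheta\sigma(p')+(1-\vartheta)\sigma(p'')$. So $\sigma$ is continuous on $\mathcal P$, and the Riemann sums also converge for $C^1$ functions $h$. ∎

### 2.2. Large deviation bounds

For a continuous vector field $a$ on $[0,1]^d$, define $G^a(0)=0$ and
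$$
G^a(x)=\omega_x+\mathsf M\big((G^a(x-e_i)+a_i(x/N))_{i}\big),\tag{2.4}
$$
with $G^a=-\infty$ outside $\mathbb Z_{\ge0}^d$. Thus a step $e_i$ into $x$ earns an extra $a_i(x/N)$. Write $G=L(0,\cdot)$ for the case $a=0$, and $L_N^a=G^a(N\mathbf 1)$. Set
$$
\Phi(a,\ell)=\inf\Big\{\int\sigma(\nabla h-a):\ h\in C^1,\ \nabla h-a\in\mathcal P\text{ everywhere},\ h(\mathbf 1)-h(0)\le\ell\Big\}.
$$
This function is jointly convex, nondecreasing in $a$, and nonincreasing in $\ell$. It satisfies
$$
\Phi\big(a+\nabla h,\ \ell+h(\mathbf 1)-h(0)\big)=\Phi(a,\ell)\qquad(h\in C^1).\tag{2.5}
$$
For $\ell>0$, testing with a linear $h$ shows that it is bounded near $(0,\ell)$, and hence continuous there. We write $\Phi(\ell)=\Phi(0,\ell)$.

**Proposition 2.2.** *Let $s_N/N\to\ell$.*

*(a) For every continuous $a$ and every $\ell'>\ell$, we have $\limsup N^{-d}\log\mathbb P[L_N^a\le s_N]\le-\Phi(a,\ell')$.*

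*(b) If $\ell>0$, then $N^{-d}\log\mathbb P[L_N\le s_N]\to-\Phi(\ell)$. If also $\ell<\ell_*$, then $\Phi(\ell)>0$.*

*Proof.* (a) By (2.5) we may add a constant to $a$ and assume that $a_i\ge T\log d$. Then $G^a(x)\ge\omega_x+G^a(x-e_i)$. Fix $\ell''\in(\ell,\ell')$. On our event, for large $N$, the function $h_N(y)=G^a(\lfloor Ny\rfloor)/N$ belongs to the set $\mathcal K$ of nondecreasing functions from $[0,1]^d$ to $[0,\ell'']$. This set is compact in $L^1$, and its members are differentiable almost everywhere [CC87].

We first show that every $h\in\mathcal K$ satisfies
$$
\int\sigma(\nabla h-a)\ge\Phi(a,\ell').\tag{2.6}
$$
Assume that the left side is finite. Let $h_\varepsilon$ be a mollification at scale $\varepsilon$, and set
$$\tilde h(y)=(1-2\varepsilon)^{-1}h_\varepsilon(y')+\delta|y|,\qquad y'=\varepsilon\mathbf 1+(1-2\varepsilon)y.$$
The distributional gradient of $h$ dominates the pointwise one. So for small $\varepsilon$, the field $\nabla\tilde h(y)-a(y)$ dominates the mollification of $\nabla h-a$ at $y'$. For small $\delta$ and $\varepsilon$, the function $\tilde h$ is admissible for $\Phi(a,\ell')$. Jensen's inequality and $\varepsilon\to0$ give (2.6).

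Now fix $h\in\mathcal K$, $M<\infty$ and $\eta>0$. Write $p=\nabla h-a$ and $\varsigma=\sigma(p)\wedge M$. Let $y$ be an interior point of differentiability of $h$ and a Lebesgue point of $\varsigma$. Choose $\delta$ with $\underline\sigma_\delta(p(y))\ge\varsigma(y)-\eta$.

A monotone function is bounded at each point by its averages over small cubes just below and just above that point. So for a cube $R$ centered at $y$ with small side $\varrho$, all functions in some $L^1$ neighborhood of $h$ in $\mathcal K$ are within $o(\varrho)$ of the tangent plane of $h$ near $R$. By superadditivity of the tilted free energy, if $h_N$ lies in this neighborhood, then the translate of $A_n(p(y),\delta)$ holds on $NR$.

Vitali's theorem gives finitely many disjoint such cubes that cover almost all of the volume. By independence, $h$ has a neighborhood that contains $h_N$ with probability at most $\exp(-N^d(\int\varsigma-4\eta))$ for large $N$. Compactness and (2.6) prove (a).

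(b) The limit follows from (a), Lemma 2.1(c), and the continuity of $\Phi$. Positivity is Kesten's argument. Choose $\ell'>\ell$ and $K$ with $\mathbb EL_K>\ell'K$. From each point of $(3K\mathbb Z\cap[0,\varepsilon N])^{d-1}\times\{0\}$, start a diagonal chain of $\lfloor(1-\varepsilon)N/K\rfloor$ cubes of side $K$. Their corner-to-corner free energies are independent copies of $L_K$. Along each chain they sum to at most $L_N+C\varepsilon N$. For small $\varepsilon$, our event thus forces an average of order $N^d$ copies of $L_K$ below $\ell'K$. Since $L_K$ is bounded below, Cramér's bound applies. ∎

### 2.3. Optimal flows

From now on, fix $\ell\in(0,\ell_*)$. For a flow $\mu$, let
$$
\mathcal D(\mu)=\inf\Big\{\int\sigma(p)\,dy+\langle p,\mu\rangle:\ p:[0,1]^d\to\mathcal P\text{ continuous}\Big\}.
$$
If $\mu=j\,dy$, then $\mathcal D(\mu)=\int\Psi(j)$. To see this, restrict $p$ to a compact convex subset of $\mathcal P$, approximate a measurable pointwise minimizer by continuous fields, and let the subset increase to $\mathcal P$.

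Taking $p=\nabla h-a$ shows that every flow of strength $\lambda$ satisfies
$$
\Phi(a,\ell')\ge\mathcal D(\mu)+\langle a,\mu\rangle-\lambda\ell'\quad\text{for all }a,\ell'.\tag{2.7}
$$
We call $\mu$ **optimal** if equality holds at $(a,\ell')=(0,\ell)$.

**Lemma 2.3.** *The subgradients of $\Phi$ at $(0,\ell)$ are exactly the pairs $(\mu,-\lambda)$ in which $\mu$ is an optimal flow of strength $\lambda$. Such flows exist, and they have $\lambda>0$. For each of them, if $s_N/N\to\ell$ and $s_N'/N\to\ell'$, then*
$$
\limsup_{N\to\infty}N^{-d}\log\frac{\mathbb P[L_N^a\le s_N']}{\mathbb P[L_N\le s_N]}\le-\langle a,\mu\rangle+\lambda(\ell'-\ell).\tag{2.8}
$$

*Proof.* By (2.7), an optimal flow gives a subgradient. Conversely, let $(\mu,-\lambda)$ be a subgradient. Monotonicity in $a$ gives $\mu\ge0$, and (2.5) shows that $\mu$ is a flow of strength $\lambda$. It is optimal because
$$\int\sigma(p)\ge\Phi(-p,0)\ge\Phi(\ell)-\langle p,\mu\rangle+\lambda\ell.$$
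Subgradients exist by continuity. Since $\Phi(\ell)>0$ and $\Phi(\ell')\le-\log F(\ell'/d)\to0$ as $\ell'\to\infty$, we have $\lambda>0$. Proposition 2.2 gives (2.8). ∎

## 3. The limiting current

Fix $s=s_N$ with $s/N\to\ell$. Let $V=\{0,\dots,N\}^d\setminus\{0\}$ and $Q=\mathbb P[\,\cdot\mid L_N\le s]$. Sums over $x\in\Gamma$ omit the origin.

We will twice use the following consequence of $\mathbb P[L_N\le s]\ge e^{-CN^d}$.

**(R)** Suppose that under $\mathbb P$ a count is stochastically dominated by a $\operatorname{Binomial}(|V|,\varpi)$ variable. Under $Q$, it exceeds $\eta N^d$ with probability at most $2^{|V|}\varpi^{\eta N^d}e^{CN^d}$. This tends to zero when $\varpi$ is small in terms of $\eta$.

### 3.1. An exact identity

Let $\pi_x$ be the gradient of $\mathsf M$ at $(G(x-e_i))_i$. It is a probability vector that does not depend on $\omega_x$. For $T=0$, ties have probability zero and $\pi_x$ is a coordinate vector. Read backward, $\Gamma$ is the Markov chain that steps from $x$ to $x-e_i$ with probability $\pi_{x,i}$.

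Let $v$ be a probability vector supported on those $i$ with $x-e_i\ge0$, and let $\operatorname{KL}$ denote relative entropy. From (2.4),
$$
\sum_iv_i\big(G(x)-G(x-e_i)\big)\ge g(v)+\zeta_v(x),\qquad\zeta_v(x):=\omega_x+T\operatorname{KL}(v\,|\,\pi_x).\tag{3.1}
$$
For $T=0$ we read $\zeta_v(x)=\omega_x$. Equality holds if $T>0$ or $v=\pi_x$. Taking $v=\pi_x$ and summing along $\Gamma$ gives
$$
L_N=\mathbf E^\omega\sum_{x\in\Gamma}\big(\omega_x+g(\pi_x)\big).\tag{3.2}
$$

Let $\mathcal H$ be surface measure on $\{L_N=s\}\subset(0,\infty)^V$. Define a number $\kappa=\kappa_N(s)$ and a probability measure $\hat Q$ by
$$
\kappa\,d\hat Q=\mathbb P[L_N\le s]^{-1}\,|\nabla L_N|_2^{-1}\prod_{x\in V}f(\omega_x)\,d\mathcal H.
$$
The total mass is finite by (3.4) below. By the coarea formula, $\hat Q$ is a version of the law given $L_N=s$, and $\log\mathbb P[L_N\le s]$ is a primitive of $\kappa_N(s)$. We write $\hat E$ for the joint expectation over $\omega\sim\hat Q$ and $\Gamma\sim\mathbf P^\omega$.

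Given the other weights, let $b_x$ be the largest value of $\omega_x$ for which $L_N\le s$, or $0$ if there is none. Let $\omega^x$ be the configuration with $\omega_x$ replaced by $b_x$.

**Lemma 3.1.** *For $x\in V$ and measurable $\Theta\ge0$,*
$$
\kappa\,\hat E\big[\Theta(\omega)\mathbf 1_{x\in\Gamma}\big]=E_Q\Big[\frac{f(b_x)}{F(b_x)}\Theta(\omega^x)\Big].
$$

*Proof.* We have $\partial L_N/\partial\omega_x=\mathbf P^\omega(x\in\Gamma)$. Up to null sets, the part of $\{L_N=s\}$ where this derivative is positive is the graph $\omega_x=b_x$ over $\{b_x>0\}$. On this graph, $(\partial L_N/\partial\omega_x)|\nabla L_N|_2^{-1}d\mathcal H$ is Lebesgue measure in the other coordinates. So the left side equals $\mathbb E[f(b_x)\Theta(\omega^x);b_x>0]/\mathbb P[L_N\le s]$. Given the other weights, the event $L_N\le s$ has probability $F(b_x)$. This gives the right side. ∎

The function $\beta$ is bounded. So for any event $A$ that does not depend on $\omega_x$,
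$$
\kappa\,\hat E[\omega_x\mathbf 1_A\mathbf 1_{x\in\Gamma}]=E_Q[\beta(b_x)\mathbf 1_A]\le C\,Q(A).\tag{3.3}
$$
Together with (3.2) and $g\le0$, this gives
$$
\kappa s\le\kappa\,\hat E\,\omega(\Gamma)=\sum_xE_Q\beta(b_x)\le CN^d.\tag{3.4}
$$

### 3.2. The path rarely visits small weights

Define a measure on $[0,\infty)$ by
$$
\nu_N=\kappa N^{-d}\,\hat E\sum_{x\in\Gamma}\delta_{\omega_x}=N^{-d}\sum_xE_Q\Big[\frac{f(b_x)}{F(b_x)}\delta_{b_x}\Big].
$$
By (3.4), its mass and first moment are bounded.

**Proposition 3.2.** *Every weak limit point $\nu$ of $(\nu_N)$ has $\nu(\{0\})=0$.*

*Proof.* We work along a subsequence on which $\nu_N\to\nu$. Fix a small $\varepsilon>0$ and then a large $n_0=n_0(\varepsilon)$. Constants $C$ do not depend on $\varepsilon$. The idea is that an atom at zero would force the path to collect weight of order $\varepsilon N$ on a set of density $o(\varepsilon)$, contrary to (3.3).

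*Step 1: clusters of small weights are rare.* Fix an integer $K\ge4/\alpha$. Let $S_\varepsilon$ be the set of endpoints of directed paths of $K$ sites in $V$ whose weights are all at most $\varepsilon$. We claim that
$$
\limsup_NN^{-d}E_Q|S_\varepsilon|=o(\varepsilon)\quad\text{as }\varepsilon\to0.\tag{3.5}
$$

Take a set $Y$ of $K$ sites and condition on the weights outside it. Since $L_N$ is convex and nondecreasing in $\omega$, the weights in $Y$ are conditioned on a convex, downward closed set. Let $B$ be the smallest extent of this set along a coordinate axis. Then $B\ge\min_{y\in Y}b_y$, and the set contains $[0,B/K]^K$. So the conditional probability that all $K$ weights are at most $\varepsilon$ is at most $(F(\varepsilon)/F(B/K))^K$.

Choose $w_0$ such that $\beta\ge\alpha/2$ on $(0,w_0]$. Then $F(\varepsilon)/F(w)\le(\varepsilon/w)^{\alpha/2}$ for $\varepsilon\le w\le w_0$. Hence
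$$
N^{-d}E_Q|S_\varepsilon|\le C\varepsilon^2+CN^{-d}\sum_yE_Q\big[(\varepsilon/b_y)^2\wedge1;\,b_y\le w_0\big]\le C\varepsilon^2+C\varepsilon\int\Big(\frac\varepsilon w\wedge\frac w\varepsilon\Big)\nu_N(dw).
$$
The last integrand is bounded and continuous. It tends to zero with $\varepsilon$ at every $w\ge0$, including $w=0$. This proves (3.5).

*Step 2: slow growth is rare.* Call $x$ **slow** if there is $y$ with $0\le y\le x$, $n=|x-y|\ge n_0$, and
$$G(x)-G(y)\le g(x-y)+2\varepsilon n.$$
We claim that, in every environment without ties,
$$
\#\{\text{slow sites}\}\le C\,|S_{C\varepsilon}|.\tag{3.6}
$$

Let $x$ be slow and put $v'=(x-y)/n$. We round $v'$ to a probability vector $v\le dv'$ from a finite set $\mathcal V$.

- If $T=0$, let $v=e_i$, where $v_i'$ is a largest coordinate.
- If $T>0$, round $\sqrt{v_i'}$ down to a multiple of $\sqrt\varepsilon$ in every coordinate except a largest one. That coordinate takes the remaining mass. Then $\sum_i(v_i-v_i')^2/v_i'\le C\varepsilon$.

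In both cases,
$$g(v')-g(v'-v/2d)-g(v/2d)\le C\varepsilon.$$
Indeed, for $T>0$ the left side is $T$ times an average of $\operatorname{KL}(v|v')$ and $\operatorname{KL}(v''|v')$, where $v''$ is the normalization of $v'-v/2d$. Each of these is bounded by the corresponding $\chi^2$ distance.

Start a random walk $X$ from $x$ that takes the step $-e_i$ with probability $v_i$. Let $n'=\lfloor n/2d\rfloor$. Let $\tau$ be the minimum of $n'$ and the first time that $X_i=y_i$ for some $i$ with $v_i>0$. As $n\to\infty$, with probability tending to one, $\tau=n'$ and $X_\tau=x-n'v+o(n)$. This is uniform in $x$ and $y$, because $\mathcal V$ is finite. Also $G(X_\tau)\ge G(y)+L^0(y,X_\tau)$. Summing (3.1) along the walk and using (2.2), we get for large $n_0$
$$
E\sum_{k<\tau}\zeta_v(X_k)\le G(x)-EG(X_\tau)-g(v)E\tau\le C\varepsilon n.
$$

Let $B_v=\{z\in S_{C'\varepsilon}:\zeta_v(z)\le C'\varepsilon\}$. Each time at which $\zeta_v(X_k)>C'\varepsilon$ spoils at most $K$ windows of $K$ consecutive times. So for a large constant $C'$, Markov's inequality gives
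$$\frac1{n'}\sum_{k<n'}P(X_k\in B_v)>\frac12.$$

Hopf's maximal inequality [Kre85, §1.6] states that a positive operator $P$ which contracts both $\ell^1$ and $\ell^\infty$ satisfies $\#\{\sup_mm^{-1}\sum_{k<m}P^k\phi>c\}\le\|\phi\|_1/c$. Apply it to the transition operator of the walk on $\mathbb Z^d$. It shows that at most $2|B_v|$ slow sites are associated with $v$.

Finally, each site lies in at most $C$ of the sets $B_v$. For $T=0$ this is trivial. For $T>0$ it follows from $\operatorname{KL}(v|\pi)\ge\sum_i(\sqrt{v_i}-\sqrt{\pi_i})^2$. Summing over $v$ proves (3.6).

*Step 3: runs of small weights on the path.* Write $\Gamma=(x_k)$ and $\omega(i,k]=\sum_{i<m\le k}\omega_{x_m}$. Call $k$ **regular** if
$$G(x_k)-G(x_i)\le\omega(i,k]+g(x_k-x_i)+\varepsilon(k-i)\quad\text{for all }i\le k-n_0.$$
For $T=0$ every index is regular. For $T>0$, condition on $x_k=x$ and on the future of the path. A given preceding segment $\xi$ of length $n$, starting from $y$, has probability $d^{-n}e^{(\omega(\xi)+G(y)-G(x))/T}$. By (2.2), the probability that $k$ is not regular is at most $\sum_{n\ge n_0}(n+1)^de^{-\varepsilon n/T}$. For large $n_0$ this is at most $\varepsilon^2$.

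Call $k<dN$ **low** if $\omega(i,k]\le\varepsilon(k-i)$ for some $i\le k-n_0$. If $k$ is low and regular, then $x_k$ is slow. Whether a site has a slow predecessor does not depend on its own weight. So (3.3)–(3.6) give
$$
\limsup_N\kappa N^{-d}\,\hat E\sum_{k\text{ low}}\omega_{x_{k+1}}=o(\varepsilon).
$$

Let $\mathcal T$ be the set of $k\ge n_0$ such that the $n_0$ weights ending at $x_k$ are all at most $\varepsilon$, and $\omega(k,dN]>\varepsilon dN$. Take the first $k\in\mathcal T$ and put $i=k-n_0$. Let $k'>k$ be the first index with $\omega(i,k']>\varepsilon(k'-i)$. Then $k,\dots,k'-1$ are low, and $\omega(k,k']\ge\varepsilon(k'-k)$. Repeat from the first element of $\mathcal T$ that is at least $k'$. This gives $\sum_{k\text{ low}}\omega_{x_{k+1}}\ge\varepsilon|\mathcal T|$. Therefore
$$
\limsup_N\kappa N^{-d}\,\hat E|\mathcal T|\to0\quad\text{as }\varepsilon\to0.\tag{3.7}
$$

*Step 4: conclusion.* Call a site tiny if its weight is at most $\eta$, where $\eta<\varepsilon<\ell/5d$. Under $\hat Q$, the path has weight greater than $s/2$ except with exponentially small probability, by (1.1). On that event, each tiny site of $\Gamma$ has weight more than $\varepsilon dN$ before it or after it. Reflecting the environment through the center of the box, with $\omega_{N\mathbf 1}$ held fixed, preserves $\hat Q$ and reverses the path. So, at the cost of a factor $2$, we may count only tiny sites with that much weight after them.

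Apart from the first $n_0$ indices, such a site either has its index in $\mathcal T$, or lies within $n_0$ steps of a site of $\Gamma$ with weight above $\varepsilon$. The number of sites of the second kind is at most
$$\frac{n_0}\varepsilon\sum_{y\in\Gamma}\omega_y\mathbf 1\{\text{some }z\ne y\text{ with }|z-y|\le n_0\text{ is tiny}\}.$$
By (3.3) and (R), their contribution to $\nu_N$ vanishes as $N\to\infty$ and then $\eta\to0$. Thus $\nu(\{0\})\le2\limsup_N\kappa N^{-d}\hat E|\mathcal T|$, and (3.7) finishes the proof. ∎

### 3.3. Two changes of variables

Let $U_x=F(\omega_x)$. Under $\mathbb P$ these are independent uniform variables. Under $Q$, given the other weights, $U_x$ is uniform on $(0,F(b_x))$.

A **cutoff** is a function $\theta\in C_c^\infty(0,1)$ such that $\chi=(\theta\circ F)/f$ takes values in $[0,1)$. By Proposition 3.2 and the first moment bound, we can make
$$\Delta_\theta=\limsup_N\int(1-\chi)\,d\nu_N$$
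as small as we like. If $\Theta$ is bounded and does not depend on $\omega_x$, Lemma 3.1 gives
$$
\kappa\,\hat E[\chi(\omega_x)\,\Theta\,\mathbf 1_{x\in\Gamma}]=E_Q[\theta'(U_x)\,\Theta].\tag{3.8}
$$
Define
$$
\bar\mu_N=\kappa N^{1-d}\hat EJ_N,\qquad\mu_N^\theta=N^{-d}\sum_{x\in V}\theta'(U_x)\,\pi_x\,\delta_{x/N}.
$$
By (3.8), $\bar\mu_N-E_Q\mu_N^\theta$ is nonnegative and has mass $\int(1-\chi)\,d\nu_N$.

**Lemma 3.3.** *Let $\mu$ be any optimal flow, and let $\lambda$ be its strength.*

*(a) For every cutoff $\theta$ and continuous field $q\ge0$, the positive part of $\langle q,\mu_N^\theta-\mu\rangle$ tends to zero in $Q$-probability.*

*(b) $\liminf\kappa N^{1-d}\ge\lambda$.*

*Proof.* Order the sites by $|x|$, and then lexicographically. We use maps in which $U_x'$ is a smooth increasing function of $U_x$, with a parameter determined by the earlier coordinates. By Fubini's theorem, the Jacobian of such a map is $\prod_x\partial U_x'/\partial U_x$.

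For small $\delta\ge0$, the map $U\mapsto U+\delta\theta(U)$ is a diffeomorphism of $(0,1)$. It raises the corresponding weight by at most $\delta$, because $\sup\chi<1$ and $f$ is continuous and positive.

(a) Put $z=(G(x-e_i))_i$ and
$$\delta_x=\mathsf M(z)-\mathsf M(z-\varepsilon q(x/N))\in[0,C\varepsilon],\qquad U_x'=U_x+\delta_x\theta(U_x).$$
Induction in (2.4) gives $G^{-\varepsilon q}(x;\omega')\le G(x;\omega)$. So the map sends $\{L_N\le s\}$ into $\{L_N^{-\varepsilon q}\le s\}$. By (2.8),
$$
E_Q\prod_x\big(1+\delta_x\theta'(U_x)\big)\le\exp\big(N^d(\varepsilon\langle q,\mu\rangle+o(1))\big).
$$
By Markov's inequality, with $Q$-probability tending to one,
$$
N^{-d}\sum_x\delta_x\theta'(U_x)\le\varepsilon\langle q,\mu\rangle+C\varepsilon^2.
$$

If $T>0$, then $\delta_x=\varepsilon q\cdot\pi_x+O(\varepsilon^2)$ uniformly. If $T=0$, then $\delta_x=\varepsilon q\cdot\pi_x$ unless two finite values $G(x-e_i)$ and $G(x-e_k)$ are within $C\varepsilon$ of each other. Fix the pair $(i,k)$. Given the earlier weights, such a near tie confines the weight at the later of the two sites to an interval of length $2C\varepsilon$. Since $F$ is uniformly continuous, (R) shows that the fraction of near ties vanishes as $N\to\infty$ and then $\varepsilon\to0$. In either case, dividing by $\varepsilon$ proves (a).

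(b) Fix $\eta>0$. By (1.2), there is a polynomial $B$ with $\beta+\eta\le B\circ F\le\beta+2\eta$. We have
$$\log F(e^{-\varepsilon}w)=\log F(w)-\int_0^\varepsilon\beta(e^{-t}w)\,dt,$$
and $\beta$ is uniformly continuous in $\log w$. So for small $\varepsilon$, the map $U\mapsto Ue^{-\varepsilon B(U)}$ is increasing and multiplies each weight by at most $e^{-\varepsilon}$.

First apply the upward map with $\delta_x=\mathsf M(z)-e^\varepsilon\mathsf M(e^{-\varepsilon}z)$, and then apply this downward map. For $T=0$ we have $\delta_x=0$. For $T>0$, Jensen's inequality gives $\delta_x\ge0$, and
$$\delta_x=-Te^\varepsilon\log\Big(\frac1d\sum_i(d\pi_{x,i})^{e^{-\varepsilon}}\Big)=-\varepsilon g(\pi_x)+O(\varepsilon^2)$$
uniformly. The new weights satisfy $\omega_x'\le e^{-\varepsilon}(\omega_x+\delta_x)$. By induction, $G(x;\omega')\le e^{-\varepsilon}G(x;\omega)$.

The logarithm of the Jacobian is
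$$-\varepsilon\sum_x\big(g(\pi_x)\theta'(U_x)+B(U_x)+U_xB'(U_x)\big)+O(\varepsilon^2N^d).$$
The $Q$-mean of $B(U_x)+U_xB'(U_x)$ is $E_QB(F(b_x))\le E_Q\beta(b_x)+2\eta$. By (3.8), (3.4) and (3.2), the mean of the sum is therefore at most
$$
\kappa\,\hat E\sum_{x\in\Gamma}\big(\chi(\omega_x)g(\pi_x)+\omega_x\big)+2\eta|V|\le\kappa s+(C\Delta_\theta+2\eta+o(1))N^d.
$$
On the other hand, (2.8) bounds the $Q$-mean of the Jacobian by $\exp(-N^d(\lambda\ell(1-e^{-\varepsilon})-o(1)))$. Apply Jensen's inequality, and let $N\to\infty$ and then $\varepsilon\to0$. We obtain
$$\lambda\ell\le\ell\liminf\kappa N^{1-d}+C\Delta_\theta+2\eta.$$
Here $C$ does not depend on $\theta$, so (b) follows. ∎

### 3.4. Proof of Theorem 1.5

Let $\mu$ be any optimal flow, of strength $\lambda$. Take expectations in Lemma 3.3(a) and let $\Delta_\theta\to0$. This shows that every limit point of $\bar\mu_N$ is at most $\mu$. The masses of $\bar\mu_N$ and $\mu$ are $d\kappa N^{1-d}$ and $d\lambda$. Lemma 3.3(b) therefore forces
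$$
\bar\mu_N\to\mu,\qquad\kappa N^{1-d}\to\lambda.\tag{3.9}
$$

Since $\mu$ was arbitrary, **the optimal flow is unique**. A continuous convex function with a unique subgradient is Gâteaux differentiable. So $\Phi'(\ell)=-\lambda$, and convexity makes $\Phi$ continuously differentiable.

The limit points of $E_Q\mu_N^\theta$ have bounded densities, and they are within $\Delta_\theta$ of $\mu$ in total variation. So $\mu=j\,dy$ is absolutely continuous. With (2.7), this proves (b).

The limits (3.9) hold for every sequence with $s/N\to\ell$. Integrating $\kappa_N$ gives $Q(L_N\le s-wN^{1-d})\to e^{-\lambda w}$ for $w\ge0$, which completes (a). It also shows that $Q$ is a mixture of the measures $\hat Q$ at levels $s-o(1)$, up to negligible mass. Hence any limit proved under $\hat Q$ for all such sequences also holds under $Q$. This gives the first claim of (c).

We record one more estimate. Fix a finite partition of $[0,1]^d$ into cubes $R$. Since $\theta'$ is bounded and $\mu$ is absolutely continuous, Lemma 3.3(a) extends to $q=\mathbf 1_Re_i$. Using $|Y|=2Y_+-Y$ and summing over $R$ and $i$, we get
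$$
\limsup_N\sum_RE_Q\big|\mu_N^\theta(R)-\mu(R)\big|\le\Delta_\theta.\tag{3.10}
$$

Now let $T>0$, let $q$ be continuous, and set $X(\omega)=\langle q,\mathbf E^\omega J_N\rangle$. Apply (3.8) with $\Theta=X(\omega^x)\,q(x/N)\cdot\pi_x$ and sum over $x$. Since $\omega^x=\omega$ under $\hat Q$,
$$
\kappa N^{1-d}\hat E[X^2]=N^{-d}\sum_xE_Q\big[\theta'(U_x)\,q(x/N)\cdot\pi_x\,X(\omega^x)\big]+O(\Delta_\theta)+o(1).
$$
Under $Q$, passing from $\omega$ to $\omega^x$ decreases no path weight, and it multiplies the partition function by $e^{(s-L_N)/T}$. So the polymer measure changes by at most $(s-L_N)/T$ in total variation. This tends to zero in probability, and we may replace $X(\omega^x)$ by $X(\omega)$.

By (3.10), the right side is then $\langle q,\mu\rangle E_QX+O(\Delta_\theta)+o(1)$. Hence $\hat E[X^2]\to(\langle q,\mu\rangle/\lambda)^2$, and the variance of $X$ tends to zero. This completes (c). ∎

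## 4. The lens

From now on $d=2$, and $\mu=j\,dy$ is the optimal flow, of strength $\lambda$. We use the coordinates $(t,r)$, in which $dy=\frac12dt\,dr$.

### 4.1. The variational problem for the quantile curves

Write $\mathbf v(a)=(\frac{1+a}2,\frac{1-a}2)$. A $1$-Lipschitz function $\xi$ that vanishes at $0$ and $2$ has a current $J[\xi]$, given by
$$\langle q,J[\xi]\rangle=\int_0^2q(t,\xi(t))\cdot\mathbf v(\xi'(t))\,dt.$$
The map $J$ is continuous under uniform convergence, and these functions form a compact set.

Let $\xi$ be a subsequential limit in law of $\Gamma_N$ under $\hat Q$. By (3.9), $\mu=\lambda EJ[\xi]$. So $\mu_1+\mu_2$ determines the law of $\xi(t)$ for almost every $t$, and by continuity for every $t$. Let $\psi(t,\cdot)$ be the distribution function of $\xi(t)$, and let $\gamma(t,\cdot)$ be its quantile function. Neither depends on the subsequence.

Let $\mathcal A$ be the class of functions on $[0,2]\times(0,1)$ that are $1$-Lipschitz in $t$, vanish at $t=0,2$, and are nondecreasing in $u$. Then $\gamma\in\mathcal A$. For $|a|\le1$ and $b\ge0$, define
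$$
W(a,b)=\lambda T\log2+\inf_{p\in\mathcal P}\Big\{\frac b2\sigma(p)+\lambda p\cdot\mathbf v(a)\Big\},\qquad\mathcal E(\tilde\gamma)=\iint W(\partial_t\tilde\gamma,\partial_u\tilde\gamma)\,dt\,du.
$$
Derivatives are taken pointwise almost everywhere. The function $W$ is concave, nonnegative, locally bounded, and nondecreasing in $b$.

**Lemma 4.1.** *Up to null sets, $\gamma$ is the unique maximizer of $\mathcal E$ on $\mathcal A$. Moreover, $\mu=\lambda\int_0^1J[\gamma(\cdot,u)]\,du$.*

*Proof.* For $\tilde\gamma\in\mathcal A$, let $\mu_{\tilde\gamma}=\lambda\int_0^1J[\tilde\gamma(\cdot,u)]\,du$. This is a flow of strength $\lambda$. The difference $\mu-\mu_\gamma$ has zero $t$-component and annihilates gradients. So its $r$-component annihilates every $\partial_rh$, and $\mu=\mu_\gamma$.

Since $\sigma\ge0$, we have $\int\sigma(p)\,dy\ge\frac12\iint\sigma(p(t,\tilde\gamma))\,\partial_u\tilde\gamma\,dt\,du$. Hence
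$$\mathcal E(\tilde\gamma)-2\lambda T\log2\le\mathcal D(\mu_{\tilde\gamma})\le\mathcal D(\mu).$$

For almost every $t$, the variable $\xi(t)$ has a density $\rho$. For those $t$, we have $\partial_u\gamma=1/\rho(\gamma)$ and $j=2\lambda\rho\,\mathbf v(\partial_t\gamma)$ almost everywhere. Since $\Psi(0)=0$, a change of variables gives
$$\mathcal E(\gamma)-2\lambda T\log2=\int\Psi(j)=\mathcal D(\mu).$$
So $\gamma$ is a maximizer. Any maximizer $\tilde\gamma$ gives an optimal flow. Uniqueness gives $\mu_{\tilde\gamma}=\mu$, so $\tilde\gamma$ and $\gamma$ are quantile functions of the same laws. ∎

### 4.2. Cutting by planes

Let $l$ be an affine function of $(t,u)$ with gradient $(a,c)$, where $c>0$. Call a function $H$ on $[t_1,t_2]\times(0,1)$ a **truncation of $\gamma-l$** if every point has a neighborhood on which
$$H=\big((\gamma-l)\vee k_1\big)\wedge k_2$$
for some constants $-\infty\le k_1\le k_2\le\infty$. Taking $k_1=k_2$ allows $H$ to be locally constant.

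**Lemma 4.2.** *(a) If a truncation vanishes at $t=t_1,t_2$, and $H(t,1-)\le H(t,0+)$ for all $t$, then $H=0$ almost everywhere.*

*(b) For each $\tau>0$ there is $c_0>0$ with the following property. If $c\le c_0$, $|a|\le1-\tau$, $t_2-t_1\ge\tau$ and $\delta>0$, then no truncation satisfies $0\le H\le\delta$, $H(t,0+)=\delta$ and $H(t,1-)=0$ for all $t$.*

*Proof.* If $|a|\ge1$, then $H$ is monotone in $t$ and (a) is immediate. So let $|a|<1$.

Locally, $\gamma-H$ is the median of $\gamma-k_2$, $l$ and $\gamma-k_1$. So it is $1$-Lipschitz in $t$ and nondecreasing in $u$. Similarly, $H+l$ is nondecreasing in $u$, which gives
$$
\int_0^1\partial_uH\,du\le H(t,1-)-H(t,0+).\tag{4.1}
$$
Almost everywhere, $\nabla H$ is either $0$ or $\nabla\gamma-\nabla l$. Let $\zeta=(\zeta_1,\zeta_2)$ be a supergradient of $W$ at $(a,c)$, and note that $\zeta_2\ge0$. Concavity gives
$$
W(\nabla\gamma-\varphi\nabla H)\ge W(\nabla\gamma)-\varphi\,\zeta\cdot\nabla H\quad\text{for }0\le\varphi\le1.\tag{4.2}
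$$

(a) Extend $H$ by zero to all times. Then $\gamma-H\in\mathcal A$. By (4.1) and (4.2), $\mathcal E(\gamma-H)\ge\mathcal E(\gamma)$. Now apply Lemma 4.1.

(b) Suppose that such an $H$ exists. Let $\varphi(t)$ be the tent function of height $1$ on $[t_1,t_1+\tau]$, and put $K=2/\tau$. Then $\tilde\gamma=(\gamma-\varphi H)/(1+K\delta)$ belongs to $\mathcal A$. Its gradient is a convex combination of $\nabla\gamma-\varphi\nabla H$ and $(-\varphi'H/K\delta,\,0)$. Use $W\ge0$, (4.1), (4.2), and an integration by parts in $t$. We get
$$
(1+K\delta)\mathcal E(\gamma)\ge(1+K\delta)\mathcal E(\tilde\gamma)\ge\mathcal E(\gamma)+\delta\big(\tfrac\tau2\zeta_2-2|\zeta_1|\big).
$$
For $c\le1$, concavity and local boundedness give $|\zeta_1|\le C/\tau$. So $\zeta_2\le C(\tau)$.

It remains to show that $\zeta_2\to\infty$ as $c\to0$, uniformly in $|a|\le1-\tau$. For $b>c$,
$$\zeta_2\ge\frac{W(a,b)-W(a,c)}{b-c}.$$
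By Dini's theorem, $W(a,c)\downarrow W(a,0)$ uniformly on $|a|\le1-\tau$. By (2.1),
$$
\frac{W(a,b)-W(a,0)}b\ge\inf_{p\in\mathcal P}\Big\{\frac{\sigma(p)}2+\frac{\lambda\,\mathsf m(p)}b\Big\}.
$$
By Lemma 2.1(b), the right side tends to infinity as $b\to0$. ∎

### 4.3. The foliation, proof of Theorem 1.1(c)

The variational problem is invariant under $\gamma(t,u)\mapsto-\gamma(t,1-u)$ and under $t\mapsto2-t$. By uniqueness, so is $\gamma$, away from its jumps in $u$. One-sided limits in $u$ are uniform in $t$, because all the curves are $1$-Lipschitz.

**Proposition 4.3.** *The function $\gamma$ extends continuously to $[0,2]\times[0,1]$, and $\gamma(\cdot,1)$ is concave.*

*Proof.* For $0<u_1<u_2\le1$ and $c>0$, let
$$\varrho(t)=\inf_{u_1<u<u_2}\big(\gamma(t,u)-cu\big).$$
Suppose that on a compact time interval $\varrho(t)<\gamma(t,u_1+)-cu_1$. If $u_2<1$, suppose also that $\varrho(t)<\gamma(t,u_2-)-cu_2$ there. We claim that $\varrho$ is concave on that interval.

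If not, $\varrho$ dips below its chord $l_0$ on arbitrarily short subintervals $[t_1,t_2]$. On a short enough one, the assumed strict inequalities also hold with $l_0$ in place of $\varrho$. Put $l=l_0(t)+cu$. Let $H=(\gamma-l)\wedge0$ for $u\in(u_1,u_2)$, and $H=0$ otherwise. This is a truncation, and it is negative on a set of positive measure. That contradicts Lemma 4.2(a) and proves the claim.

Take $(u_1,u_2)=(\frac12,1)$ and $c>4$. The claim applies on $[0,2]$, and $\varrho+c\to\gamma(\cdot,1-)$ as $c\to\infty$. So $\gamma(\cdot,1-)$ is concave.

Next, let $D(t)=\gamma(t,u_0+)-\gamma(t,u_0-)$ be the jump at some $u_0\in(0,1)$. Consider a compact interval on which $D\ge3D_0>0$. Take $(u_1,u_2)=(u_0-\varepsilon,u_0+\varepsilon)$ and $c=2D_0/\varepsilon$. For small $\varepsilon$ the claim applies, and
$$\gamma(t,u_0-\varepsilon)\le\varrho(t)+cu_0\le\gamma(t,u_0-).$$
So $\gamma(\cdot,u_0-)$ is concave on the interval. By symmetry, $\gamma(\cdot,u_0+)$ is convex there. Thus $D$ is convex on each component of $\{D>0\}$, and it vanishes at the ends of that component. Hence $D\equiv0$. ∎

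**Proposition 4.4.** *On each compact subset of $(0,2)\times(0,1)$, the derivative $\partial_u\gamma$ is bounded below by a positive constant wherever it exists.*

*Proof.* For $(t,u)\in(0,2)\times(0,1)$ we have $|\gamma(t,u)|<\min(t,2-t)$. Otherwise a positive fraction of the curves would run along a side of the square, contrary to the absolute continuity of $\mu$. So on our compact set, $|\gamma|\le\min(t,2-t)-3\tau$ for some $\tau>0$.

Let $c=\min(c_0,\tau)$, with $c_0$ from Lemma 4.2(b). Suppose that $\partial_u\gamma(t_0,u_0)<c$ at a point of the compact set. Put $r_0=\gamma(t_0,u_0)$ and
$$f_a(t,u)=\gamma(t,u)-r_0-a(t-t_0)-c(u-u_0),\qquad a\in\mathbb R.$$
There are points $z_i=(t_0,u_i)$ with $u_1<u_0<u_2$ and $f_a(z_1)>0>f_a(z_2)$ for all $a$.

*Step 1: for every $a$, the component $O$ of $\{f_a>0\}\subset[0,2]\times[0,1]$ that contains $z_1$ meets the side $u=1$.*

Suppose not. If $O$ also avoids $t=0$ and $t=2$, then $(f_a-\eta)_+\mathbf 1_O$ contradicts Lemma 4.2(a) for small $\eta>0$. So by symmetry we may assume that $O$ meets $t=0$.

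The function $f_a(0,\cdot)$ then has a zero in $[0,1]$, since otherwise $O$ would reach $u=1$. Hence $|r_0-at_0|\le c$, which gives $|a|\le1-\tau$.

Choose a simple polygonal path in $O$ that crosses the rectangle $[0,t_0]\times[0,1]$ from $t=0$ to $t=t_0$. On this path, $f_a>2\delta$ for some $\delta>0$. Remove the path from the rectangle, and let $O'$ be the component that contains the side $u=1$. It does not meet the side $u=0$. Set
$$H=\big((f_a-\delta)_+\wedge\delta\big)\mathbf 1_O\ \text{ on }O',\qquad H=\delta\ \text{ off }O'.$$
Near the path, $H=\delta$. So $H$ is a truncation of $f_a-\delta$, equal to $\delta$ at $u=0$ and to $0$ at $u=1$. This contradicts Lemma 4.2(b).

Symmetrically, the component of $\{f_a<0\}$ that contains $z_2$ meets the side $u=0$.

*Step 2: a winding argument.* Extend $f_a$ continuously to $u\in\mathbb R$, with slope $1$ in $u$ outside $[0,1]$. Let $A=4/\tau$. Choose $u_*>1$ so large that $f_a(\cdot,u_*)>0$ for all $|a|\le A$.

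By Step 1, there is a path in $\{f_a>0\}$ from $z_1$ to $(t_0,u_*)$. Let $\Theta(a)$ be the change of its argument around $z_2$. Also by Step 1, $z_2$ is joined to infinity within $\{f_a<0\}$. So loops in $\{f_a>0\}$ do not wind around $z_2$, and $\Theta(a)$ does not depend on the choice of path. One path serves for all nearby values of $a$. Hence $\Theta$ is constant on $[-A,A]$.

For $a=\pm A$, we may use the polygonal path
$$z_1\to(t_0\mp\tau,u_1)\to(t_0\mp\tau,u_*)\to(t_0,u_*).$$
These two paths form a rectangle around $z_2$. So $\Theta(A)$ and $\Theta(-A)$ differ by $2\pi$, a contradiction. ∎

By these two propositions, $\gamma(t,\cdot)$ is continuous and strictly increasing for each $t\in(0,2)$. Its inverse $\psi(t,\cdot)$ is Lipschitz, locally uniformly in the interior of $\Omega$. Since $\gamma(t,0)=-\gamma(t,1)$, Theorem 1.1(c) follows. ∎

### 4.4. Convergence of the path, proof of Theorem 1.1(a) and (b)

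It remains to show that the limit $\xi$ stays on one curve. Fix $0<t_1<t_2<2$ and a small $\varepsilon>0$. Let $\Sigma$ be the part of the square with $t_1\le t\le t_2$, and set
$$\Xi=(\psi\vee\varepsilon)\wedge(1-\varepsilon).$$
By Proposition 4.4, $\Xi$ is Lipschitz in $r$ on a neighborhood of $\Sigma$. It is also Lipschitz in $t$ there, because $\xi$ is $1$-Lipschitz. It is constant along every curve $\gamma(\cdot,u)$, so $\nabla\Xi\cdot j=0$ almost everywhere. Its mollifications $\Xi_n$ therefore satisfy
$$
\int_\Sigma|\nabla\Xi_n\cdot j|\,dy\to0.\tag{4.3}
$$

Let $k_1=\lfloor t_1N\rfloor$. For $|x|\ge k_1$, define
$$\phi(x)=\mathbf E^\omega[\Xi(x_{k_1}/N)\mid x\in\Gamma],$$
computed with the backward chain started at $x$. This definition also makes sense for $T=0$.

Couple the backward chains by letting each site choose a predecessor independently, with law $\pi_x$. The resulting paths coalesce when they meet, so they never cross. Hence $\phi$ is nondecreasing in the first coordinate of $x$ and nonincreasing in the second.

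Neither $\pi_x$ nor $\phi(x-e_i)$ depends on $\omega_x$. Telescoping $\Xi_n$ along $\Gamma$ and using (3.8), we get
$$
\begin{aligned}
&\kappa N^{-1}\hat E\Big[\Xi(x_{k_1}/N)\big(\Xi_n(t_2,\Gamma_N(t_2))-\Xi_n(t_1,\Gamma_N(t_1))\big)\Big]\\
&\qquad=N^{-2}E_Q\sum_{x/N\in\Sigma,\ |x|>k_1}\theta'(U_x)\sum_i\pi_{x,i}\,\phi(x-e_i)\,\partial_i\Xi_n(x/N)+O(\Delta_\theta)+o(1).
\end{aligned}\tag{4.4}
$$

Cut the square into $k^2$ cells $R$. Only $O(k)$ cells meet the lines $t=t_1$ and $t=t_2$. On the cells inside $\Sigma$, the oscillations of $\phi$ telescope along antidiagonals, so their sum is $O(k)$. We may therefore replace $\phi$ by one random constant in $[0,1]$ on each cell, and $\nabla\Xi_n$ by its value at the center $y_R$. For fixed $\theta$ and $n$, the error is $O(1/k)$. The remaining term is at most
$$\sum_{R\subset\Sigma}E_Q\big|\nabla\Xi_n(y_R)\cdot\mu_N^\theta(R)\big|$$
in absolute value.

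Now use (3.10), and let $N\to\infty$, $k\to\infty$ and $\Delta_\theta\to0$, in this order. Then (4.4) becomes
$$
\lambda\,\Big|E\Big[\Xi(t_1,\xi(t_1))\big(\Xi_n(t_2,\xi(t_2))-\Xi_n(t_1,\xi(t_1))\big)\Big]\Big|\le\int_\Sigma|\nabla\Xi_n\cdot j|\,dy.
$$
By (4.3), the variables $Y_i=\Xi(t_i,\xi(t_i))$ satisfy $E[Y_1(Y_2-Y_1)]=0$. They have the same law, since $\psi(t,\xi(t))$ is uniform. Hence $E[(Y_2-Y_1)^2]=0$.

Letting $\varepsilon\to0$, we find that $\psi(t,\xi(t))$ equals one uniform variable $\mathsf U$ at all rational times in $(0,2)$. By continuity, $\xi=\gamma(\cdot,\mathsf U)$. This identifies every subsequential limit under $\hat Q$. As in Section 3.4, the limit also holds under $Q$, which proves (a).

Finally, let $T>0$. By (a), every subsequential limit of the random measure $\mathbf P^\omega(\Gamma_N\in\cdot)$ is almost surely carried by the curves $\gamma(\cdot,u)$. By Theorem 1.5(c), its current is almost surely $\mu/\lambda$. So its marginal at $t=1$ is the law of $\gamma(1,\mathsf U)$. Since $\gamma(1,\cdot)$ is injective, the label $u$ is uniform under this measure. This proves (b). ∎
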